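\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CPbar}{\overline{\C P^2}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Exotic immersed surfaces with knot group $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

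\begin{abstract}
We show that the smooth unknotting problem for immersed surfaces in $S^4$ has a negative answer in every genus.
If $g+c_+\geq 1$ and $c_-\geq 4(g+c_+)$, then infinitely many smoothly immersed surfaces in $S^4$, with pairwise non-diffeomorphic exteriors, are topologically isotopic to the standard genus $g$ surface with $c_+$ positive and $c_-$ negative double points.
We also find, for every $g\geq 1$, infinitely many smoothly distinct but topologically unknotted embedded surfaces of genus $g$ in a definite $4$-manifold.
The examples are connected sums.
They are detected by an adjunction inequality in the infinite cyclic cover of the exterior, which, unlike the Seiberg--Witten invariants of the branched covers, survives arbitrarily many connected sums.
\end{abstract}
\maketitle

\section{Introduction}

An immersed surface in a simply-connected $4$-manifold is an \emph{immersed $\Z$-surface} if its complement has fundamental group $\Z$.
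There are now strong unknotting theorems for such surfaces in the topological category.
Embedded $\Z$-surfaces in $S^4$ are unknotted, by work of Freedman--Quinn~\cite{FQ}, Conway--Powell~\cite{CP} and Conway~\cite{Con}.
Conway and Miller~\cite{CM} showed that an immersed $\Z$-surface in $S^4$ is standard precisely when the equivariant intersection form of its exterior is standard.
Behind these theorems lies the question of whether they hold smoothly, and \cite[Remark~1.7]{CM} proposes using the topological classification to produce exotic immersed surfaces.

Theorem~\ref{thm:Immersed} produces such surfaces in $S^4$, in every genus and with arbitrarily many double points of both signs.
Theorem~\ref{thm:Embedded} produces embedded examples of every positive genus in definite $4$-manifolds.
Both are applications of Theorem~\ref{thm:Adjunction}, an adjunction inequality for connected sums of tori.

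\subsection{Results in $S^4$}

A surface has \emph{type} $(g;c_+,c_-)$ if it has genus $g$, with $c_+$ positive and $c_-$ negative double points.
The \emph{standard} surface of this type is the result of adding local double points to an unknotted surface.

\begin{theorem}
\label{thm:Immersed}
Let $g,c_+,c_-$ be non-negative integers with $g+c_+\geq 1$ and $c_-\geq 4(g+c_+)$.
There are infinitely many smoothly immersed $\Z$-surfaces of type $(g;c_+,c_-)$ in $S^4$ such that
\begin{itemize}
\item each of them is topologically isotopic to the standard surface of this type;
\item no two of them have diffeomorphic exteriors.
\end{itemize}
The same holds with the roles of $c_+$ and $c_-$ exchanged.
\end{theorem}

In other words, for any genus and any number of double points of one sign, the smooth version of \cite[Theorem~1.1]{CM} fails once there are enough double points of the other sign.

The closest earlier result is due to Akbulut, who embedded the fishtail neighborhood in $S^4$ in infinitely many ways with exotic complements~\cite{Akb99}, \cite[Theorem~3]{Akb10}.
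Together with \cite[Theorem~1.2]{CM}, this gives exotic copies of the standard sphere with one double point.
We know of no earlier exotic copy of a standard orientable surface in $S^4$ that has positive genus, or that has double points of both signs.
For nonorientable surfaces, exotic embeddings in $S^4$ go back to Finashin, Kreck and Viro~\cite{FKV}, and are now known even for the projective plane~\cite{Miy}.

\subsection{Results in definite $4$-manifolds}

Blowing up the double points leads to embedded surfaces.
An embedded surface is \emph{topologically unknotted} if it bounds a locally flat handlebody.

\begin{theorem}
\label{thm:Embedded}
For every $g\geq 1$ and $c\geq 4g$, the manifold $\#_c\CPbar$ contains infinitely many smoothly embedded, topologically unknotted surfaces of genus $g$ whose exteriors are pairwise non-diffeomorphic.
\end{theorem}

Topologically unknotted but smoothly knotted surfaces were previously constructed in certain indefinite $4$-manifolds by Hoffman--Sunukjian~\cite{HS} and Torres~\cite{Tor}.

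\begin{remark}
We do not settle the smooth unknotting conjecture for embedded orientable surfaces in $S^4$: our construction uses four double points for each handle.
Section~\ref{sec:Questions} explains what would be needed to remove them.
\end{remark}

\subsection{The adjunction inequality}

The method of~\cite{FKV} is to realize the double branched cover as a manifold of algebraic origin on which the covering involution is complex conjugation.
For an embedded orientable surface in $S^4$ this is only possible in genus one, since the branch set is then a Lagrangian surface of self-intersection zero.
Higher genus can be reached by taking connected sums, but the branched cover is then a connected sum and its Seiberg--Witten invariants vanish.
We work with the infinite cyclic cover of the exterior instead.

\begin{definition}
\label{def:Real}
A \emph{real $\Z$-torus} is a closed symplectic $4$-manifold $(X,\omega)$ together with an involution $\sigma$ such that $\sigma^*\omega=-\omega$, the fixed set of $\sigma$ is a torus, the quotient $Q:=X/\sigma$ is simply-connected, and the image $F\subset Q$ of the fixed set is a $\Z$-surface.
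\end{definition}

The fixed torus is Lagrangian, so $F$ has a preferred push-off.
Following Fintushel and Stern~\cite{FS04}, we say that $F$ has \emph{nonzero defect} if some curve on this push-off links $F$ nontrivially.
The infinite cyclic cover $E_F^\infty$ of the exterior of $F$ maps to $X$, so the canonical class $K_X$ determines a homomorphism
$$\kappa_F\colon H_2(E_F^\infty)\to\Z,\qquad \kappa_F(t\alpha)=-\kappa_F(\alpha).$$
Now consider a connected sum $F=F_1\#\cdots\# F_h\subset Q_1\#\cdots\# Q_h\#_r\CPbar$ of real $\Z$-tori.
The group $H_2(E_F^\infty)$ is the direct sum of the $H_2(E_{F_i}^\infty)$ and the span of the lifted exceptional classes.
Define $\kappa_F$ to be $\kappa_{F_i}$ on the former and zero on the latter.

\begin{theorem}
\label{thm:Adjunction}
Let $F$ be a connected sum as above, with $h\geq 1$ and $r\geq 0$, in which every $F_i$ has nonzero defect.
Every closed, connected, oriented, smoothly embedded surface $\Sigma\subset E_F^\infty$ of positive genus satisfies
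$$|\kappa_F([\Sigma])|+\Sigma\cdot\Sigma\leq 2g(\Sigma)-2.$$
\end{theorem}

The proof shows that each compact subset of $E_F^\infty$ embeds in a closed symplectic manifold.
The defect makes the Lagrangian push-off homologically essential in the exterior.
After perturbing the symplectic form, this lets us close up large finite covers of each $E_{F_i}$, and then join the results by fibre sums that are disjoint from these covers.

To apply the theorem, we need real $\Z$-tori with nonzero defect.
We obtain them by an equivariant version of Fintushel--Stern knot surgery~\cite{FS98}.
Downstairs this is a tangle replacement along an annulus, an operation introduced in~\cite{FKV} and developed by Finashin~\cite{Fin}.
The work lies in arranging simultaneously that the surface stays orientable, that its group is $\Z$, and that the defect is nonzero.

\subsection*{Organization}
Section~\ref{sec:Covers} proves Theorem~\ref{thm:Adjunction}.
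Section~\ref{sec:Construction} constructs a family of real $\Z$-tori and the associated immersed spheres in $S^4$.
Section~\ref{sec:Topological} shows that these are topologically standard, and Section~\ref{sec:Proofs} proves Theorems~\ref{thm:Immersed} and~\ref{thm:Embedded}.
Section~\ref{sec:Questions} lists open questions.

\subsection*{Conventions}
Manifolds and surfaces are smooth and oriented unless stated otherwise, and immersions are generic.
We set $\Lambda:=\Z[t^{\pm1}]$.
The exterior of a surface $S$ is $E_S$, and $\varphi\colon H_1(E_S)\to\Z$ is the linking number with $S$.
Homology with coefficients in $\Lambda$ is taken with respect to $\varphi$.
For a $\Z$-surface, $E_S^n$ and $E_S^\infty$ are the $n$-fold and infinite cyclic covers.
Numbered results of~\cite{CM} refer to the October 2024 version.

\section{Symplectic covers of torus exteriors}
\label{sec:Covers}

This section proves Theorem~\ref{thm:Adjunction}.

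\subsection{Closing up finite covers}

Let $F$ be a real $\Z$-torus.
The equivariant Weinstein theorem identifies a neighborhood of the fixed torus with $T^2\times D^2$, where
$$\omega=dp_1\wedge d\theta_1+dp_2\wedge d\theta_2,\qquad \sigma(\theta,p)=(\theta,-p),\qquad \theta_i\in\R/\Z.$$
The \emph{Lagrangian push-off} of $F$ is the image of $T^2\times\{p\}$ for some $p\neq0$.
The \emph{defect} is the integer $k\geq0$ for which $\varphi$ maps the first homology of the push-off onto $k\Z$.
It is even, because the push-off lifts to $X$.

\begin{remark}
\label{rem:Framing}
Let $\xi$ be a nowhere zero vector field tangent to a fibration of $F$ by circles.
We may choose the coordinates so that $\xi$ is a positive multiple of $\partial_{\theta_2}$.
Consequently the Lagrangian push-off is given, up to homotopy, by any normal field $v$ with $\omega(\xi,v)>0$.
\end{remark}

For $n$ even, $E_F^n$ covers the exterior of the fixed torus in $X$, so it inherits the form $\omega$.
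The next proof combines Gompf's perturbation of Lagrangian tori~\cite{Gom} with Thurston's construction of symplectic forms on fibrations~\cite{Thu}.

\begin{proposition}
\label{prop:Filling}
Assume that $F$ has defect $k>0$, and let $n$ be a positive multiple of $k$.
There is a closed symplectic manifold $M=E_F^n\cup (T^2\times D^2)$ in which the tori $T^2\times\{\operatorname{pt}\}$ are symplectic, and whose canonical class restricts on $E_F^n$ to the pullback of $K_X$.
\end{proposition}

\begin{proof}
Choose the coordinates so that $\varphi$ takes the values $k$ and $0$ on the $\theta_1$- and $\theta_2$-circles.
Write $p=\varrho(\cos\pi\tau,\sin\pi\tau)$.
A collar of $\partial E_F$ has coordinates $(\theta_1,\theta_2,\tau)\in(\R/\Z)^3$ and $\varrho$.
On it, $\varphi$ is represented by $d\vartheta$, where $\vartheta:=\tau+k\theta_1$.

The kernel of $H_2(\partial E_F;\R)\to H_2(E_F;\R)$ is the image of $H_3(E_F,\partial E_F;\R)\cong H^1(E_F;\R)=\R\varphi$.
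It is therefore spanned by a torus on which $\vartheta$ is constant.
Since $d\vartheta\wedge d\theta_2$ vanishes on that torus, it extends from the collar to a closed form $\eta$ on $E_F$.
For small $\epsilon>0$, the form $\omega_\epsilon:=\omega+\epsilon\eta$ on $E_F^n$ is symplectic and has the same canonical class as $\omega$.

Because $k$ divides $n$, a collar of $\partial E_F^n$ is the product of a torus, with coordinates $(\vartheta,\theta_2)\in\R/n\Z\times\R/\Z$, and an annulus, with coordinates $\tau\in\R/k\Z$ and $\varrho$.
Substituting $\theta_1=(\vartheta-\tau)/k$ gives
\begin{equation}
\label{eq:Form}
\omega_\epsilon=\epsilon\, d\vartheta\wedge d\theta_2+df_1\wedge d\vartheta+df_2\wedge d\theta_2+\nu,
\end{equation}
where $f_1,f_2$ are functions and $\nu$ is a $2$-form on the annulus.
Any form of this shape is closed, and satisfies
$$\omega_\epsilon^2=2(\epsilon\nu-df_1\wedge df_2)\wedge d\vartheta\wedge d\theta_2.$$
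Cap off the annulus with a disk.
Extend $f_1$ and $f_2$ over the disk arbitrarily, and then extend $\nu$ so that $\epsilon\nu-df_1\wedge df_2$ is an area form.
Now~\eqref{eq:Form} extends $\omega_\epsilon$ symplectically over $T^2\times D^2$, and it is nondegenerate on the torus fibres.
\end{proof}

\subsection{Connected sums}

We use the following facts about a closed, simply-connected, symplectic $4$-manifold $Z$ with $b_2^+>1$.
By Taubes~\cite{Tau94,Tau96}, $Z$ has simple type and $\pm K_Z$ are basic classes.
By the blow-up formula~\cite{FS95}, any blow-up of $Z$ has simple type and has the basic classes $\pm K_Z\pm e_1\pm\dots\pm e_l$.
In a manifold of simple type, a basic class $K$ and an embedded connected surface $\Sigma$ of positive genus satisfy $|K\cdot\Sigma|+\Sigma\cdot\Sigma\leq 2g(\Sigma)-2$, whatever the sign of $\Sigma\cdot\Sigma$~\cite{KM,OS}.
Averaging over the signs of the $e_i$, we get
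\begin{equation}
\label{eq:Adjunction}
|K_Z\cdot\Sigma|+\Sigma\cdot\Sigma\leq 2g(\Sigma)-2
\end{equation}
for every such surface in any blow-up of $Z$.

\begin{proof}[Proof of Theorem~\ref{thm:Adjunction}]
The exterior $E_F$ is obtained by gluing the $E_{F_i}$ along neighborhoods $S^1\times D^2$ of meridians in their boundaries, and then blowing up.
Thus $E_F^\infty$ is obtained by gluing the $E_{F_i}^\infty$ along copies of $\R\times D^2$, and then blowing up.
As $\Sigma$ is compact, it lies in a finite blow-up of a boundary connected sum
$$P_1\natural\cdots\natural P_h,$$
where $P_i\subset E_{F_i}^\infty$ is a compact connected submanifold and the sums are taken along $3$-balls $[-N,N]\times D^2$ in $\partial E_{F_i}^\infty$.
Choose a common multiple $n$ of the defects, so large that each $P_i$ embeds in $E_{F_i}^n$.
Let $M_i\supset E_{F_i}^n$ be the manifold given by Proposition~\ref{prop:Filling}.

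After rescaling the forms, take the symplectic sum~\cite{Gom} of $M_1,\dots,M_h$ with an elliptic $K3$ surface, along the tori $T^2\times\{0\}\subset M_i$ and $h$ nearby regular fibres.
Call the result $Z$.
It has $b_2^+>1$, since the complement of the fibres in $K3$ contains two further nuclei~\cite{GM}.
It is simply-connected: $\pi_1(E_{F_i}^n)$ is generated by the $\vartheta$-circle, which is glued to a curve in a fibre, and the meridians of the fibres are glued to $\tau$-circles, which are null-homotopic in $E_{F_i}^n$.

The manifold $Z$ contains the $E_{F_i}^n$ disjointly, with connected complement.
Joining the $P_i$ by thickened arcs in this complement embeds $P_1\natural\cdots\natural P_h$ in $Z$.
Hence $\Sigma$ embeds in a blow-up of $Z$, with the same self-intersection and with $K_Z\cdot\Sigma=\kappa_F([\Sigma])$.
The theorem follows from~\eqref{eq:Adjunction}.
\end{proof}

\section{Real $\Z$-tori with nonzero defect}
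\label{sec:Construction}

This section builds immersed $\Z$-spheres $S_n\subset S^4$ of type $(0;1,4)$.
Resolving the positive double point of $S_n$ and blowing up the negative ones will give a real $\Z$-torus $F_n\subset\#_4\CPbar$.
Section~\ref{sub:Annulus} describes an annulus attached to the standard sphere, and Section~\ref{sub:Tangle} performs surgery along it.
Sections~\ref{sub:Group} and~\ref{sub:Defect} calculate the group and the defect, and Section~\ref{sub:Family} produces the infinite family.

\subsection{An annulus attached to the standard sphere}
\label{sub:Annulus}

Consider the involution $\sigma(z,w)=(1/\bar z,1/\bar w)$ of $\C P^1\times\C P^1$.
Its quotient is the double $S^4=B_+\cup B_-$ of the bidisk, where $B_+=\{|z|,|w|\leq1\}$ carries the complex orientation and $B_-$ the opposite one.
The fixed set is the unknotted torus $F^\circ=S^1\times S^1$.

\begin{construction}[The annulus $A$ and the sphere $S^\circ$]
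For a small $\epsilon>0$, the equation
$$w^2(1+\epsilon z^2)=z^2+\epsilon$$
defines a smooth $\sigma$-invariant anticanonical curve $C$.
Its quotient is the annulus $A=C\cap B_+$, a double cover of the $z$-disk with two branch points.
The two circles of $\partial A$ are close to $\{w=\pm z\}\subset F^\circ$, and they cut $F^\circ$ into two annuli.
One of these contains the curve $\{w=iz\}$.
Call the other one $\Omega$.

Let $N\subset F^\circ$ be the thin annulus bounded by the curves $\{w=ie^{\pm i\delta}z\}$.
Replace $N$ by the two disks $\{w=ie^{\pm i\delta}z\}\subset B_-$, and call the resulting sphere $S^\circ$.
Exactly one of the disks has its complex orientation, and $B_-$ is oppositely oriented, so the double point of $S^\circ$ is positive.
Resolving it gives back $F^\circ$.
\end{construction}

\begin{construction}[The region $S^1\times\B$]
\label{cons:Region}
Blow up four interior points of $A$ and their conjugates.
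We obtain a Kähler surface $X^\circ$ with an anti-symplectic involution $\sigma$.
Its quotient is $Q=\#_4\CPbar$, with exceptional spheres $e_1,\dots,e_4$.
The proper transform of $C$, which we still call $C$, has square zero and represents $-K_{X^\circ}$.

Its normal bundle has degree zero and has orientable real part, so it is equivariantly trivial.
Hence, after rescaling $\omega$, the curve $C$ has a neighborhood $C\times D^2$ with coordinates $x,y\in\R/2\pi\Z$ and $\zeta\in D^2$, in which
$$\omega=dx\wedge dy+\omega_{D^2},\qquad\sigma(x,y,\zeta)=(x,-y,\bar\zeta).$$
The quotient of this neighborhood is $S^1\times\B$, where $\B$ is a $3$-ball.
Both $F^\circ$ and $S^\circ$ meet it in $S^1\times(a\cup b)$, where $a=\{y=0,\ \zeta\in\R\}$ and $b=\{y=\pi,\ \zeta\in\R\}$.
Set $s:=\arg\zeta$, so that each strand has its ends at $s=0$ and $s=\pi$.
Let $P\subset\partial\B$ be the complement of the four ends.
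It contains the curve $m=\{y=\pi/2\}$, and the curve $\{s=\pi/2\}$, which we denote by $y$.
We also write $x$ for the curve $S^1\times\{\operatorname{pt}\}$.

Each strand has one end in $\Omega$.
Replacing $\zeta$ by $-\zeta$ or by $\pm e^{iy}\zeta$ if necessary, we arrange that
\begin{equation}
\label{eq:Ends}
\text{the ends in $\Omega$ are the end of $a$ at $s=0$ and the end of $b$ at $s=\pi$.}
\end{equation}
With the boundary orientation, the circles of $\partial A$ are parallel in $F^\circ$.
The $x$-direction agrees with this orientation on just one of them.
So, with respect to the $x$-direction, $\Omega$ lies on the same side of both circles.
The orientation of $F^\circ$ therefore directs both strands towards $\Omega$, or both away from it.
By~\eqref{eq:Ends}, one strand runs from $s=0$ to $s=\pi$ and the other from $s=\pi$ to $s=0$.
\end{construction}

\begin{construction}[Blowing down]
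\label{cons:Blowdown}
We may assume that $e_i$ meets $S^1\times\B$ in a single disk $\{x=x_i,\ y=y_i\}$, with the $x_i$ distinct.
Push this disk out of $S^1\times\B$, across the half of $\{x_i\}\times\B$ that contains $a$.
Now $e_i$ meets $S^\circ$ in two points of opposite sign, next to the ends of $a$.
Blowing down the $e_i$ returns $S^4$, leaves $S^1\times\B$ unchanged, and turns $S^\circ$ into a sphere $S^{(1)}$ of type $(0;1,4)$.
Each modification takes place in a ball that meets $S^\circ$ in a trivial disk.
Hence $S^{(1)}$ is the connected sum of $S^\circ$ and four spheres with one negative double point each.

Let $W$ be the exterior of $S^{(1)}$ with the interior of $S^1\times\B$ removed.
\end{construction}

\begin{lemma}
\label{lem:W}
The group $\pi_1(W)$ is free abelian of rank two, and is generated by the image of $\pi_1(P)$.
The kernel of $\varphi$ on $\pi_1(W)$ is generated by $m$.
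Furthermore $y=m^{\pm1}$ and $\varphi(x)=0$.
\end{lemma}

\begin{proof}
We begin with $S^4\setminus(S^\circ\cup A)$.
Both branch points of $A$ identify the meridians of its two sheets, so $\pi_1(B_+\setminus A)=\Z\langle m\rangle$.
The complement of the two disks in $B_-$ has group $\Z^2$, generated by meridians $d_1$ and $d_2$.
These two pieces meet in the complement in $S^3$ of the Hopf band $F^\circ\setminus N$.
This is a solid torus with core $\{w=iz\}$, so for suitable orientations
$$\pi_1(S^4\setminus(S^\circ\cup A))=\langle m,d_1,d_2\mid [d_1,d_2]=1,\ m^2=d_1d_2\rangle.$$
Let $\mu$ and $\mu'$ be the meridians at the two ends of $a$, where $\mu'$ is at the end in $\Omega$.
Then $\mu$ is one of the $d_i^{\pm1}$ and $\mu'=\mu m^{\pm1}$.
So $\mu$ and $\mu'$ generate the group.

Blowing up a point of $A$ changes the exterior of $A$ by attaching a $(-1)$-framed $2$-handle along $m$.
The sphere $e_i$ is the core of this handle, capped off by a disk that meets the two ends of $a$.
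Blowing it down replaces the handle by a collar containing the trace of a crossing change between these ends.
This adds the relation $[\mu,\mu']=1$.
Hence $\pi_1(W)$ is the abelianization of the group above, which is $\Z^2$ with basis $\mu,m$.

The curve $y$ encloses the two ends at $s=0$.
By~\eqref{eq:Ends}, these have meridians $\mu'$ and $\mu$, and the strands cross $\partial\B$ there in opposite directions.
So $y=m^{\pm1}$.
Finally, $x$ is homotopic to a push-off of a component of $\partial A$ into the interior of $B_+$, which does not link the surface.
\end{proof}

The group of the trivial tangle is generated by $\pi_1(P)$, so Lemma~\ref{lem:W} shows that $S^{(1)}$ is a $\Z$-sphere.
Its five summands are then $\Z$-spheres as well.
They are topologically standard by \cite[Theorem~1.2]{CM}, and hence so is $S^{(1)}$.

\subsection{The trefoil tangle}
\label{sub:Tangle}

We recall symplectic knot surgery~\cite{FS98}.
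Let $C\times D^2$ be a product neighborhood as in Construction~\ref{cons:Region}, and let $Y$ be the exterior of a fibred knot $J$.
Replace $C\times D^2$ by $S^1_x\times Y$, gluing the meridian of $J$ to the $y$-circle and the longitude to $\partial D^2$.
The fibration of $Y$ extends the function $y$.
Choose a closed $2$-form $\varpi$ on $Y$ that is positive on the fibres and agrees with $\omega_{D^2}$ near the boundary.
Then $dx\wedge dy+\varpi$ extends the symplectic form, and the canonical class increases by $2g(J)[C]$.

\begin{construction}
\label{cons:Tangle}
For $q\in\{1,3\}$, set $f(u,v):=u^2-v^q$ and consider the knot
$$K_q=\{f=0\}=\{(r_1e^{iqs},r_2e^{2is})\}\subset S^3\subset\C^2.$$
Its exterior $Y_q$ is fibred by $y:=\arg f$, and $(y,s)$ are coordinates on $\partial Y_q$.
Complex conjugation $\rho$ acts on $\partial Y_q$ by $(y,s)\mapsto(-y,-s)$.
The fixed circle $O$ of $\rho$ meets $Y_q$ in the two arcs $a=O\cap\{f>0\}$ and $b=O\cap\{f<0\}$.
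The quotient $Y_q/\rho$ is a $3$-ball, and we write $T_q$ for the exterior of the tangle $a\cup b$ in it.

Perform knot surgery along $C\subset X^\circ$ using $K_q$ and these coordinates.
After replacing $\varpi$ by $(\varpi-\rho^*\varpi)/2$, the involution $\sigma$ extends anti-symplectically as $\operatorname{id}\times\rho$.
Call the result $X^{(q)}$.
In the quotient we have only changed the tangle in $\B$.
So $X^{(q)}/\sigma=Q$, and we obtain a torus $F^{(q)}\subset Q$ and a sphere $S^{(q)}\subset S^4$ of type $(0;1,4)$, with
$$E_{S^{(q)}}=W\cup_{S^1\times P}(S^1\times T_q).$$
By Construction~\ref{cons:Region}, their orientations induce an orientation of $O$.
For $q=1$ nothing changes, so the notation $S^{(1)}$ is consistent and $F^{(1)}=F^\circ$.
\end{construction}

Set $\iota(u,v):=(\im u,\im v)\in\R^2$.
This vector vanishes exactly on $O$, and $\iota\circ\rho=-\iota$.
We choose signs so that, on $T_q$, the homomorphism $\varphi$ counts the counterclockwise half-turns of $\iota$.

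\subsection{The knot group}
\label{sub:Group}

\begin{proposition}
\label{prop:Group}
The sphere $S^{(3)}$ is a $\Z$-sphere.
\end{proposition}

\begin{proof}
We first describe $\pi_1(T_3)$.
The torus $\{|u|=r_1\}$ has coordinates $(\theta,\psi)=(\arg u,\arg v)$, and it splits $S^3$ into solid tori $U=\{|u|\leq r_1\}$ and $V=\{|v|\leq r_2\}$.
The walls $\{\psi=0\}$ and $\{\psi=\pi\}$ cut $(U\setminus O)/\rho$ into a ball.
So its group is free on two meridians $\beta$ and $\gamma$, dual to these walls.
A path records a letter whenever it crosses a wall, with exponent $+1$ if $\iota$ is turning counterclockwise.
Likewise, the group of $(V\setminus O)/\rho$ is free on meridians $\alpha$ and $\gamma'$, dual to $\{\theta=0\}$ and $\{\theta=\pi\}$.

The arc $K_3/\rho$ is the image of the segment $(3s,2s)$, for $0\leq s\leq\pi$, and its complement in the quotient of the torus is connected.
Place the basepoint on the left of this segment, near the origin.
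By van Kampen's theorem the four letters generate $\pi_1(T_3)$, and each loop in the quotient of the torus that misses $O$ and the arc gives a relation.
A half-circle around a point of $(\pi\Z)^2$ projects to a loop, and we use the following two.
\begin{itemize}
\item Follow the left side of the segment across $\theta=\pi$, and go around $(\pi,\pi)$.
This loop reads $\gamma'\gamma'\gamma'^{-1}$ in $V$ and $\gamma$ in $U$.
So $\gamma'=\gamma$.
\item Pass to the right side of the segment by a counterclockwise half-circle around the origin, which crosses $\theta=0$ and $\psi=0$.
Follow the right side across $\theta=\pi$, and go around $(2\pi,\pi)$.
Reading this loop in $V$ and in $U$ gives
\begin{equation}
\label{eq:Relation}
\alpha\gamma\alpha\gamma^{-1}\alpha^{-1}=\beta\gamma\beta^{-1}.
\end{equation}
\end{itemize}
The meridians at the ends of $a$ and $b$ with $s=0$ are $\alpha$ and $\beta$.
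The segment crosses $\psi=\pi$ once, with $\iota$ turning counterclockwise, so the meridian at the end of $b$ with $s=\pi$ is $\gamma\beta\gamma^{-1}$.
All three lie in the image of $\pi_1(P)$.

By Lemma~\ref{lem:W}, the group of $S^{(3)}$ is generated by $\alpha,\beta,\gamma$, and the image of $\pi_1(P)$ in it is abelian.
By~\eqref{eq:Ends}, both $\alpha$ and $\gamma\beta\gamma^{-1}$ are positive meridians of $\Omega$, so they agree in the abelian group $\pi_1(W)$.
Thus
$$[\alpha,\beta]=1\qquad\text{and}\qquad\beta=\gamma^{-1}\alpha\gamma.$$
It follows that $\alpha$ commutes with $\gamma\alpha\gamma^{-1}$.
Relation~\eqref{eq:Relation} now reads $\gamma=\beta^{-1}(\gamma\alpha\gamma^{-1})\beta$, so $\gamma$ commutes with $\alpha$.
Therefore $\beta=\alpha$ and $\gamma=\alpha$.
The group is cyclic and surjects onto $\Z$.
\end{proof}

The exterior of $S^{(3)}$ is obtained from the exterior of $F^{(3)}$ by removing neighborhoods of the $e_i$ and of the disk $\{w=iz\}\subset B_-$.
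The inclusion $E_{S^{(3)}}\subset E_{F^{(3)}}$ is thus surjective on $\pi_1$, and $\varphi$ extends over $E_{F^{(3)}}$.
Hence $F^{(3)}$ is a real $\Z$-torus.

\subsection{The defect}
\label{sub:Defect}

\begin{proposition}
\label{prop:Defect}
The torus $F^{(3)}$ has nonzero defect.
\end{proposition}

\begin{proof}
We compare $F^{(3)}$ with $F^{(1)}=F^\circ$.
Fibre both tori by circles parallel to $\partial A$, and let $\xi$ be a tangent field that equals $\pm\partial_x$ on $S^1\times(a\cup b)$.
By Remark~\ref{rem:Framing}, the Lagrangian push-offs can be taken to agree outside $S^1\times\B$.
Inside $S^1\times\B$, the condition on the normal field is that $dy$ does not vanish on it.
The push-off of $F^\circ$ is homotopic to a parallel torus in the interior of $B_+$, so $\varphi$ vanishes on it.

Let $\ell_q\subset F^{(q)}$ be a curve that meets each fibre once, that runs along $a$ and $b$, and that is independent of $q$ outside $S^1\times\B$.
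It enters $\Omega$ along one strand and leaves along the other.
By~\eqref{eq:Ends}, it traverses both strands in the same direction, say from $s=0$ to $s=\pi$.

Push both strands off using the field $i(u,-1)$.
This is allowed, because $df(i(u,-1))=i(2u^2+qv^{q-1})$ is a positive multiple of $i$ along $O$.
Both push-offs lie in the region $\{0<y<\pi\}$.
Close each of them up to a loop in $T_q$, using the arc $\{y=\pi/2,\ 0\leq s\leq\pi\}$ in $P$, and call the loops $a_q$ and $b_q$.
The push-off of $\ell_q$ is homologous to the sum of $a_q$, $b_q$, and a cycle outside $S^1\times\B$ that does not depend on $q$.
It therefore suffices to show that
$$\varphi(a_3)+\varphi(b_3)\neq\varphi(a_1)+\varphi(b_1).$$

We count, with sign, the moments at which $\iota$ is horizontal.
There are none along the pushed-off strands, where $\im v<0$.
Along the closing arc, $\iota$ is close to $(r_1\sin qs,r_2\sin 2s)$, except near the endpoints, where a small positive multiple of $(u,-1)$ has to be added.
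As $s$ goes from $0$ to $\pi$, the vector $\iota$ is horizontal exactly twice.
\begin{itemize}
\item Near $s=0$, its first coordinate is positive and its second changes from negative to positive.
This counts $+1$.
\item Near $s=\pi/2$, its second coordinate changes from positive to negative, and its first has the sign of $\sin(q\pi/2)$.
This counts $-1$ if $q=1$ and $+1$ if $q=3$.
\end{itemize}
The loops traverse this arc backwards.
So $\varphi(a_1)=\varphi(b_1)=0$ and $\varphi(a_3)=\varphi(b_3)=-2$, and the push-off of $\ell_3$ has linking number $\pm4$ with $F^{(3)}$.
\end{proof}

\subsection{An infinite family}
\label{sub:Family}

\begin{construction}
\label{cons:Family}
Retain a collar of $S^1\times\partial\B$ in which the product coordinates are still defined.
Let $C'$ and $C''$ be two parallel tori in this collar of the form $C\times\{\zeta\}$, with $\zeta$ purely imaginary.
In the quotient, each is the product of $S^1$ with an unknot in $\B$ that is parallel to the curve $y$.
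By Lemma~\ref{lem:W}, there is an integer $j$ for which the curve $x':=xy^{j}$ is null-homotopic in $W$.

Let $J_n$ be the $(2,2n+1)$ torus knot, which is fibred of genus $n$.
Perform knot surgery along $C'$ using $J_n$, gluing the meridian of $J_n$ to $x'$ and the $S^1$-factor to $y$.
Perform the conjugate surgery along $\sigma(C')$.
We obtain a symplectic manifold $X_n$ with an anti-symplectic involution, a torus $F_n$ in its quotient, and an immersed sphere $S_n$.
\end{construction}

\begin{proposition}
\label{prop:Family}
The surface $S_n$ is a $\Z$-sphere of type $(0;1,4)$ in the standard $S^4$.
The surface $F_n\subset\#_4\CPbar$ is a real $\Z$-torus with nonzero defect, and $K_{X_n}=(4n+1)[C'']$.
\end{proposition}

\begin{proof}
Let $Y$ be the exterior of $J_n$.
View $S^4$ as the result of surgery on a circle $S^1\times\{\operatorname{pt}\}$ in $S^1\times S^3\supset S^1\times\B$.
The exterior of $C'$ in $S^1\times S^3$ is a copy of $T^2\times D^2$ in which $y$ bounds a meridian disk.
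So the knot surgery turns $S^1\times S^3$ into $\partial(D^2\times Y)$, and the circle becomes a meridian of $J_n$.
For one of the two framings, surgery on this meridian gives $\partial(D^2\times B^3)=S^4$.
The framings are exchanged by the diffeomorphism of $D^2\times Y$ that rotates $D^2$ according to the fibration $Y\to S^1$.
Hence the ambient manifold of $S_n$ is $S^4$, and that of $F_n$ is its fourfold blow-up.

The curve $x'$ is null-homotopic in the complement of $C'$.
So the meridian of $J_n$ is trivial in the group of $S_n$, and therefore all of $\pi_1(Y)$ is trivial there, including the longitude.
The longitude is glued to the meridian of $C'$.
It follows that $S_n$ and $F_n$ have the same groups as $S^{(3)}$ and $F^{(3)}$.

The surgery is disjoint from the Lagrangian push-off and does not alter $\varphi$, so the defect is unchanged.
The canonical class $-[C'']$ of $X^\circ$ increases by $2[C'']$ in Construction~\ref{cons:Tangle}, and by $2n[C'']$ in each of the two surgeries of Construction~\ref{cons:Family}.
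\end{proof}

\section{The topological type}
\label{sec:Topological}

This section shows that the surfaces just constructed are topologically standard.
By \cite[Theorem~1.1]{CM}, an immersed $\Z$-surface in $S^4$ is topologically isotopic to the standard one if and only if their exteriors have isometric equivariant intersection forms.
We will show that the form does not depend on the tangle.

\begin{proposition}
\label{prop:Standard}
The sphere $S_n$ is topologically isotopic to the standard sphere of type $(0;1,4)$.
\end{proposition}

\begin{proof}
The exterior of $J_n$ admits a map to a solid torus that is a homology equivalence and the identity on the boundary.
Since $\varphi$ vanishes on the region of the knot surgery, this gives a degree one $\Lambda$-homology equivalence $E_{S_n}\to E_{S^{(3)}}$.
So these exteriors have isometric forms.
As $S^{(1)}$ is standard, it remains to compare $S^{(3)}$ with $S^{(1)}$.

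Fix $q\in\{1,3\}$ and set $E:=E_{S^{(q)}}$.
By \cite[Lemma~6.1, Propositions~6.2 and~7.1, and Lemma~10.3]{CM}, we have $H_2(E;\Lambda)\cong\Lambda^5$, and the equivariant intersection form is $(t-1)(t^{-1}-1)\lambda_q$ for a nonsingular hermitian form $\lambda_q$.

We claim that the image $L$ of $H_2(W;\Lambda)\to H_2(E;\Lambda)$ is a summand of corank one.
Since $\varphi(x)=0$, excision gives
$$H_i(E,W;\Lambda)\cong H_i(T_q,P;\Lambda)\oplus H_{i-1}(T_q,P;\Lambda).$$
The left side vanishes for $i\leq1$, because $\pi_1(E)=\Z$.
The pair $(T_q,P)$ is homotopy equivalent to a relative $2$-complex of Euler characteristic $1$.
So $H_2(T_q,P;\Lambda)$ is stably free of rank one, and hence free.
By Lemma~\ref{lem:W}, $H_1(W;\Lambda)=\Lambda/(t-1)$, and we obtain the exact sequence
$$H_2(W;\Lambda)\to H_2(E;\Lambda)\to\Lambda\to\Lambda/(t-1)\to0.$$
Thus $H_2(E;\Lambda)/L\cong(t-1)\Lambda$ is free of rank one, which proves the claim.

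As $\lambda_q$ is nonsingular, $L=e^\perp$ for a unimodular vector $e$, and $L^\perp=\Lambda e$.
The torus $S^1\times y\subset\partial W$ lifts to a class in $L\cap L^\perp$.
This class is nonzero, because it maps to the class of a symplectic torus in $X^{(q)}$.
Hence $e$ is isotropic, and $\Lambda e$ is the radical of $L$.
Consequently the nonsingular rank three form
$$D:=e^\perp/\Lambda e$$
is, up to the factor $(t-1)(t^{-1}-1)$, the equivariant intersection form of $W$ modulo its radical.
In particular, $D$ does not depend on $q$.

Choose $e'$ with $\lambda_q(e',e)=1$.
The orthogonal complement of the span of $e$ and $e'$ is isometric to $D$.
Evaluating $D$ at $t=1$ gives a unimodular form of odd rank, which is therefore odd.
After adding a vector of this complement to $e'$ if necessary, we may assume that $\lambda_q(e',e')$ is even at $t=1$.
Then $\lambda_q(e',e')=p+\bar p$ for some $p\in\Lambda$, and $e'-pe$ is isotropic.
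Therefore
$$\lambda_q\cong D\oplus\begin{pmatrix}0&1\\1&0\end{pmatrix}$$
for both values of $q$.
\end{proof}

Let $S_n'\subset S^4$ be the torus of type $(1;0,4)$ obtained by resolving the positive double point of $S_n$.
Blowing up its double points gives $F_n$.

\begin{proposition}
\label{prop:StandardTori}
The torus $S_n'$ is topologically isotopic to the standard surface of type $(1;0,4)$, and $F_n$ is topologically unknotted.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:Standard} gives an orientation-preserving homeomorphism of $S^4$ that takes $S_n$ to $S^{(1)}$.
By \cite[Lemma~12.10 and Remark~12.11]{CM}, it can be chosen to match given charts around the double points.
We use the smooth charts in which the resolution and the blow-ups are performed.
The homeomorphism then carries $S_n'$ to the resolution of $S^{(1)}$.
This resolution is the connected sum of $F^\circ$ and four topologically standard spheres, so it is topologically standard.
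After blowing up, the homeomorphism carries $F_n$ to the unknotted torus $F^\circ\subset Q$.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:Proofs}

We distinguish our surfaces using a minimal genus invariant of generating sets, in the spirit of Akbulut and Yasui~\cite{AY}.

\begin{definition}
Let $E$ be a compact $4$-manifold with $\pi_1(E)\cong\Z$.
Define $G(E)$ to be the least integer $G\geq0$ such that $H_2(E^\infty)$ is generated, as a $\Lambda$-module, by closed, connected, embedded surfaces $\Sigma$ of positive genus satisfying
$$2g(\Sigma)-2-\Sigma\cdot\Sigma\leq G.$$
\end{definition}

The module $H_2(E^\infty)$ is finitely generated, so $G(E)$ is finite.
It is invariant under orientation-preserving diffeomorphisms.

\begin{lemma}
\label{lem:Bound}
Let $F=\#_hF_n\subset\#_{4h+r}\CPbar$, with $h\geq1$ and $r\geq0$.
Suppose that $E\subset E_F$ is a compact codimension zero submanifold whose inclusion is an isomorphism on $\pi_1$.
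Suppose also that $E$ contains the copy of $E_{S_n}$ in the first summand.
Then $G(E)\geq 4n+1$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:Family}, $\kappa_F$ is divisible by $4n+1$.
We claim that it does not vanish on $H_2(E_{S_n}^\infty)$.

The torus $C''$ lifts to $E_{S_n}^\infty$.
Its class in $H_2(X_n;\Q)$ is nonzero, since $C''$ is symplectic, and $\sigma$ acts on this class by $-1$.
So $C''$ remains nonzero in $H_2(E_{S_n}^\infty;\Q)/(t+1)$.
By Proposition~\ref{prop:Standard}, the equivariant intersection form $\lambda$ of $E_{S_n}$ is nondegenerate at $t=-1$.
Hence some class $\alpha$ satisfies $\lambda(\alpha,C'')(-1)\neq0$.
This number is twice the intersection number of $\alpha$ and $C''$ in $X_n$, so $\kappa_F(\alpha)\neq0$.
This proves the claim.

Since $\kappa_F(t\alpha)=-\kappa_F(\alpha)$, every generating set of $H_2(E^\infty)$ contains a surface $\Sigma$ with $\kappa_F([\Sigma])\neq0$.
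Theorem~\ref{thm:Adjunction} then gives $2g(\Sigma)-2-\Sigma\cdot\Sigma\geq|\kappa_F([\Sigma])|\geq4n+1$.
\end{proof}

\begin{customthm}{\ref{thm:Immersed}}
If $g+c_+\geq1$ and $c_-\geq4(g+c_+)$, then infinitely many smoothly immersed $\Z$-surfaces in $S^4$, with pairwise non-diffeomorphic exteriors, are topologically isotopic to the standard surface of type $(g;c_+,c_-)$.
The same holds with $c_+$ and $c_-$ exchanged.
\end{customthm}

\begin{proof}
Set $h:=g+c_+$ and $r:=c_--4h$.
Let $R$ be one of the four local summands of $S^{(1)}$ from Construction~\ref{cons:Blowdown}.
It is a topologically standard sphere with one negative double point, and by construction its blow-up is smoothly unknotted.
Consider
$$\mathcal{S}_n:=(\#_gS_n')\,\#\,(\#_{c_+}S_n)\,\#\,(\#_rR)\subset S^4.$$
This is a $\Z$-surface of type $(g;c_+,c_-)$.
Equivariant intersection forms add under connected sum.
So $\mathcal{S}_n$ is topologically standard, by Propositions~\ref{prop:Standard} and~\ref{prop:StandardTori} and \cite[Theorem~1.1]{CM}.

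Resolving the positive double points of $\mathcal{S}_n$ and blowing up the negative ones gives $F=\#_hF_n\subset\#_{4h+r}\CPbar$.
These operations take place in a neighborhood of $\mathcal{S}_n$, so $E_{\mathcal{S}_n}\subset E_F$.
Lemma~\ref{lem:Bound} applies, and gives $G(E_{\mathcal{S}_n})\geq4n+1$.

At $t=-1$, the equivariant intersection form of $E_{\mathcal{S}_n}$ has signature $c_+-c_-\neq0$.
So any diffeomorphism between two of these exteriors preserves orientations, and hence preserves $G$.
As $G(E_{\mathcal{S}_n})$ is unbounded, the exteriors realize infinitely many diffeomorphism types.
The last assertion follows by reflecting $S^4$.
\end{proof}

\begin{customthm}{\ref{thm:Embedded}}
For $g\geq1$ and $c\geq4g$, there are infinitely many smoothly embedded, topologically unknotted surfaces of genus $g$ in $\#_c\CPbar$ with pairwise non-diffeomorphic exteriors.
\end{customthm}

\begin{proof}
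Take $F=\#_gF_n\subset\#_c\CPbar$.
It is topologically unknotted by Proposition~\ref{prop:StandardTori}, and $G(E_F)\geq4n+1$ by Lemma~\ref{lem:Bound}.
The exteriors have signature $-c\neq0$, so we conclude as in the previous proof.
\end{proof}

\section{Open questions}
\label{sec:Questions}

The negative double points in our construction serve to reduce the self-intersection of $C$ from $8$ to $0$.
They play no role in Theorem~\ref{thm:Adjunction}, which suggests the following question.

\begin{question}
Is there a real $\Z$-torus with nonzero defect whose ambient manifold is $S^4$?
\end{question}

A single such torus $F$ would disprove the smooth unknotting conjecture in every positive genus.
Indeed, $\#_gF$ would be topologically unknotted by~\cite{CP,Con}.
The infinite cyclic cover of the exterior of a smoothly unknotted surface of positive genus contains a punctured $S^2\times S^2$, and hence a torus of positive self-intersection.
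Theorem~\ref{thm:Adjunction} rules this out for $\#_gF$.
The double branched cover of $F$ would be a symplectic manifold homeomorphic to $S^2\times S^2$.
Exotic manifolds of this kind have recently been announced~\cite{Pen}, but we do not know whether they admit suitable involutions.

The exterior of a surface that smoothly splits off a trivial handle also has a punctured $S^2\times S^2$ in its infinite cyclic cover.
Our method therefore cannot treat such surfaces, and this is why the number of double points in Theorem~\ref{thm:Immersed} grows with the genus.

\begin{question}
Does the standard surface of type $(g;c_+,c_-)$ have exotic copies whenever $c_++c_-\geq1$?
In particular, does the standard sphere of type $(0;1,1)$ have exotic copies?
\end{question}

\begin{thebibliography}{FKV88}

\bibitem[Akb99]{Akb99} S.~Akbulut, \emph{A fake cusp and a fishtail}, arXiv:math/9904058.

\bibitem[Akb10]{Akb10} S.~Akbulut, \emph{Knot surgery and Scharlemann manifolds}, arXiv:1011.6274.

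\bibitem[AY13]{AY} S.~Akbulut and K.~Yasui, \emph{Cork twisting exotic Stein $4$-manifolds}, J. Differential Geom. 93 (2013), 1--36.

\bibitem[Con26]{Con} A.~Conway, \emph{Unknotting orientable surfaces}, arXiv:2609.06544.

\bibitem[CM24]{CM} A.~Conway and A.~N.~Miller, \emph{Immersed surfaces with knot group $\Z$}, arXiv:2410.04635.

\bibitem[CP23]{CP} A.~Conway and M.~Powell, \emph{Embedded surfaces with infinite cyclic knot group}, Geom. Topol. 27 (2023), 739--821.

\bibitem[Exo26]{Pen} \emph{Exotic symplectic $S^2\times S^2$ and $\C P^2\#\CPbar$ via pencils}, arXiv:2612.33972.

\bibitem[Fin02]{Fin} S.~Finashin, \emph{Knotting of algebraic curves in $\C P^2$}, Topology 41 (2002), 47--55.

\bibitem[FKV88]{FKV} S.~Finashin, M.~Kreck and O.~Viro, \emph{Non-diffeomorphic but homeomorphic knottings of surfaces in the $4$-sphere}, Lecture Notes in Math. 1346, Springer, 1988, 157--198.

\bibitem[FS95]{FS95} R.~Fintushel and R.~Stern, \emph{Immersed spheres in $4$-manifolds and the immersed Thom conjecture}, Turkish J. Math. 19 (1995), 145--157.

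\bibitem[FS98]{FS98} R.~Fintushel and R.~Stern, \emph{Knots, links, and $4$-manifolds}, Invent. Math. 134 (1998), 363--400.

\bibitem[FS04]{FS04} R.~Fintushel and R.~Stern, \emph{Invariants for Lagrangian tori}, Geom. Topol. 8 (2004), 947--968.

\bibitem[FQ90]{FQ} M.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[Gom95]{Gom} R.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995), 527--595.

\bibitem[GM93]{GM} R.~Gompf and T.~Mrowka, \emph{Irreducible $4$-manifolds need not be complex}, Ann. of Math. 138 (1993), 61--111.

\bibitem[HS20]{HS} N.~Hoffman and N.~Sunukjian, \emph{Null-homologous exotic surfaces in $4$-manifolds}, Algebr. Geom. Topol. 20 (2020), 2677--2685.

\bibitem[KM94]{KM} P.~Kronheimer and T.~Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994), 797--808.

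\bibitem[Miy23]{Miy} J.~Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in $4$-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

\bibitem[OS00]{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{The symplectic Thom conjecture}, Ann. of Math. 151 (2000), 93--124.

\bibitem[Tau94]{Tau94} C.~Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

\bibitem[Tau96]{Tau96} C.~Taubes, \emph{SW $\Rightarrow$ Gr: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996), 845--918.

\bibitem[Thu76]{Thu} W.~Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976), 467--468.

\bibitem[Tor]{Tor} R.~Torres, \emph{Smoothly knotted and topologically unknotted nullhomologous surfaces in $4$-manifolds}.

\end{thebibliography}

\end{document}
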